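# High-accuracy convex optimization in nearly linear memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Writing down an $\varepsilon$-minimizer of a Lipschitz convex function of $d$ variables takes about $n=d\log(d/\varepsilon)$ bits. We show that, for every $\delta>0$, one can be found with $O(n^{1+\delta})$ bits of memory in quasi-polynomial time $n^{O(\log\log(d/\varepsilon))}$. The time is polynomial for functions with a Lipschitz Hessian and for a broad class of nonsmooth semialgebraic functions. Previous algorithms for general convex functions with this much memory needed a number of queries polynomial in $1/\varepsilon$ or exponential in a power of $d$. The main tool is a theorem saying that a random section of a convex function, of dimension only $n^{\alpha}$, sees curvature in all $d$ directions.

## 1. The problem and the result

Limited-memory quasi-Newton methods, such as the diagonal-plus-rank-one method of Becker and Fadili [1], try to remove ill-conditioning from a possibly nonsmooth convex problem while storing only a few vectors. Can a few vectors provably do the work of a full $d\times d$ metric? Woodworth and Srebro [2] formalized this as an open problem on memory versus oracle queries.

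Let $f$ be convex and 1-Lipschitz on the unit ball $\mathbb B\subset\mathbb R^d$, with $f(0)=0$. We seek $x\in\mathbb B$ with $f(x)\le\min f+\varepsilon$.

**Best previous results.**

- Subgradient descent uses $O(d\log\frac1\varepsilon)$ bits and $O(\varepsilon^{-2})$ queries. Cutting-plane methods use $O(d\log\frac1\varepsilon)$ queries but at least $d^2$ bits [2].
- The recursive method of Blanchard, Zhang and Jaillet [3] uses $O(d^{1+\delta}\log\frac1\varepsilon)$ bits and $(d\log\frac1\varepsilon)^{O(d^{1-\delta})}$ queries. The recent accounts [6, 8] list no better tradeoff.
- Lower bounds for minimization are polynomial in $d$ [4, 5, 6]. For randomized algorithms with $M$ bits, the best is $\tilde\Omega(d^2/\sqrt M)$ [6].
- The related *feasibility* problem provides only a separation oracle. There, nearly linear memory forces $(1/\varepsilon)^{\Omega(1)}/\mathrm{poly}(d)$ queries when $\varepsilon\ge e^{-d^{o(1)}}$ (Blanchard [7]), and $\exp(d^{\Omega(1)})$ queries when $\varepsilon\le e^{-d}$ (Yu and Blanchard [8]). Both bounds allow randomization.

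**Model.** The oracle returns $f(x)$ to a requested precision and answers a repeated query in the same way. No gradients are needed. Memory counts all work space, including any random bits that are reused. Throughout,
$$L\ge\log_2(2d/\varepsilon)\ \text{ is an integer},\qquad n=dL .$$

Call $f$ **$L$-tame** if one of the following holds.

- **(S)** The Hessian of $f$ exists and is $2^L$-Lipschitz.
- **(A)** For every affine map $T:\mathbb R^3\to\mathbb R^d$, the graph of $f\circ T$ is a Boolean combination of sign conditions on at most $2^L$ real polynomials of degree at most $2^L$.

With $L$ logarithmic in the problem size and in $1/\varepsilon$, class (A) contains maxima of affine functions, largest eigenvalues of affine symmetric matrices, LASSO objectives and Lovász extensions of submodular functions. The last two have only polynomially many pieces on each 3-dimensional section. The algorithm is given no formula for $f$.

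**Theorem 1.** *Fix $\delta>0$. There are randomized algorithms that use $O_\delta(n^{1+\delta})$ bits of memory and return an $\varepsilon$-minimizer with probability at least $2/3$. Their running time and number of queries are*

*(a) $n^{O_\delta(\log L)}$ for every convex 1-Lipschitz $f$;*

*(b) $n^{O_\delta(1)}$ if $f$ is also $L$-tame.*

For example, when $\log(1/\varepsilon)=d^{0.1}$, part (a) lowers the best query bound for this memory from $\exp(O(d^{0.1}))$ to $\exp(O(\log^2d))$. Together with [7], it shows that minimization is superpolynomially easier than feasibility in small memory.

**Idea.** The algorithm keeps a full metric adapted to the current level set. It stores only about $n^{\delta/2}$ vectors, and recomputes entries of the metric from function values near their span. Sections 3 and 4 show that these values determine the metric in every direction. Sections 5 and 6 give the algorithm.

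## 2. Conventions and three lemmas

By increasing $L$, we may assume that $n$ exceeds a constant depending on $\delta$. Implied constants may depend on $\delta$. We use the following terms.

- "poly" means $n^{O(1)}$. Note that $n\le4^L$.
- "Negligible" means $O_A(n^{-A})$ for every $A$.
- "Whp" means with probability $1-O(n^{-4})$.
- "Accurately" means within $2^{-CL}$, for any prescribed constant $C$, using numbers of $O(L)$ bits.

We write $B[z]=z^{\top}Bz$ and $\Delta_uF(y)=F(y+u)+F(y-u)-2F(y)$. The letter $\xi$ denotes a standard Gaussian vector.

**Lemma 2 (linear algebra).** *Let $P$ have $O(L)$-bit dyadic entries, with $2^{-O(L)}I\preceq P\preceq2^{O(L)}I$ and Cholesky factorization $P=R^\top R$. Any entry of $R$ or $R^{-1}$ can be computed accurately and deterministically with $O(n)$ bits, poly time and poly requests for entries of $P$.*

*Proof.* Each such entry is, up to sign, a minor of $P$ divided by the square root of a product of two leading principal minors. After scaling, a minor is an integer of $O(n)$ bits.

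Modulo a prime between $d+1$ and poly, Newton's identities give a determinant from the traces of the first $d$ powers of the matrix. These traces are computed by repeated matrix–vector products in $O(d\log n)$ bits. Combine the residues, one prime at a time, by Chinese remaindering. ∎

The next proof uses a fixed-point normalization of the kind familiar from M-estimators of scatter.

**Lemma 3 (sampling).** *Let $B\succeq0$ be a random $d\times d$ matrix with finite mean. Suppose that $\Pr(B[z]\ge w(z))\ge\rho>0$ for all unit $z$, where $\inf w>0$. Let $B_1,\dots,B_N$ be pairwise independent copies of $B$. With probability at least $1-64d^2/(\rho^2N)$,*
$$\frac1N\sum_iB_i[z]\ge\frac{\rho\,w(z)}{16d}\qquad\text{for all unit }z.$$

*Proof.* Put $\tau=\rho/(4d)$ and $\zeta=\frac14\inf w$. The map
$$S\mapsto\zeta I+\tau^{-1}\,\mathbb E\frac{B}{1+\operatorname{tr}S^{-1}B}$$
is continuous, order preserving and bounded. Its iterates from $\zeta I$ increase to a fixed point $S$.

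Put $T=\operatorname{tr}S^{-1}B$ and $\hat B=S^{-1/2}BS^{-1/2}/(1+T)$. Then $\operatorname{tr}\hat B=T/(1+T)\le1$ and $\mathbb E\hat B=\tau(I-\zeta S^{-1})$. Hence $\Pr(T\ge1)\le2\tau d=\rho/2$. Since $T<1$ implies $B\preceq S$, we get $S[z]\ge w(z)$ for all unit $z$.

By Chebyshev's inequality, with the stated probability the average of the $\hat B_i$ is within $\tau/2$ of its mean in Frobenius norm. Then $\frac1N\sum B_i\succeq\tau(S/2-\zeta I)$, which gives the claim. ∎

**Lemma 4 (approximate kernels move slowly).** *Let $M(t)$ be a matrix with $d$ columns whose entries are real polynomials of degree at most $D$. Let $\eta,W>0$. Outside a set of $t$ of Lebesgue measure at most $80(dD)^2/W$, the following holds. Whenever $|z|\le1$ and $|M(t)z|\le\eta$, there is $z'$ with*
$$|z'|\le2W,\qquad|M'(t)z-M(t)z'|\le2W\eta .$$

*Proof.* Let $\hat M=\binom{M}{\eta I}$, and let $\omega(t)$ be the exterior product of its columns. Let $\Pi$ be the orthogonal projection onto its range. Then
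$$\big\|(I-\Pi)\hat M'(\hat M^\top\hat M)^{-1/2}\big\|_F\le|\omega'|/|\omega| .$$
To see this, make the columns orthonormal at the given $t$ by a constant change of basis. Their normal derivatives then contribute mutually orthogonal terms to $\omega'$.

So if $|\omega'|\le W|\omega|$, the vector $\hat M'z$ is within $W|\hat Mz|\le2W\eta$ of some $\hat Mz'$. This is the conclusion.

It remains to bound the measure of the set where $|\omega'|>W|\omega|$. At each such $t$, the polynomial $q=\langle\xi,\omega\rangle$ satisfies $|q'|>W|q|/20$ with probability at least $1/2$. Since $\deg q\le dD$, this inequality forces $t$ to lie within $20dD/W$ of a complex root of $q$. Apply Fubini's theorem. ∎

## 3. A small random section sees all curvature

Fix $\alpha=\delta/2$, and put
$$k=\lceil n^\alpha\rceil,\qquad\mu=n^{-9},\qquad\theta=\mu/n^2 .$$
Let $G,G'$ be independent $d\times k$ standard Gaussian matrices. For $a$ uniform on the sphere $S^{k-1}$ and $b$ uniform on $\{\pm1\}^k$, set
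$$x_b=Gb/\sqrt k,\qquad X=\sqrt{1-\theta^2}\,x_b+\theta\,G'a .$$
For fixed $a,b$, the vector $X$ is standard Gaussian. For fixed $G,G'$, it lies in a subspace of dimension at most $2k$.

**Theorem 5.** *Let $\varphi:\mathbb R^d\to\mathbb R$ be convex, 2-Lipschitz and smooth, with bounded derivatives of every positive order. Suppose that $\mathbb E\nabla^2\varphi(\xi)\succeq\mu I$. Then whp over $G,G'$,*
$$\mathbb E_{a,b}\nabla^2\varphi(X)\succeq n^{-O(1)}I .$$
*The constants do not depend on the bounds for the higher derivatives.*

It matters that the matrix field is a Hessian. The field $xx^\top$ has Gaussian mean $I$, but its average over the section has rank at most $2k$.

*Proof.* The plan is to show that an approximate null vector is also approximately killed by all low-order derivatives of the Hessian. This will contradict the hypothesis.

**Step 1: averaging over $a$ gives almost a polynomial.** Put
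$$H(x)=\mathbb E_a\nabla^2\varphi\big(\sqrt{1-\theta^2}\,x+\theta G'a\big)\succeq0 .$$
Let $w_j$ be the squared Gaussian $L^2$ norm of the degree-$j$ Hermite component of $\nabla^2\varphi$, using the Frobenius norm on matrices. Since $|\nabla\varphi|\le2$, we have $w_j\le4(j+1)$.

As a function of $(x,G')$, the degree-$j$ component of $H$ has squared norm $w_j\,\mathbb E\varrho^j$. Here $\varrho=1-\theta^2|a-a'|^2/2$, and $a'$ is an independent copy of $a$. The spherical cap bound $\Pr(|a-a'|\le t)\le t^{k-1}$ gives
$$\mathbb E\varrho^j\le j^{-(k-1)/4}+e^{-\theta^2\sqrt j/2}.$$
With $D=\lceil(n/\theta)^4\rceil$, the sum $\sum_{j>D}j^2\,\mathbb E\varrho^j$ is therefore negligible. Also,
$$\mathbb E_{G'}\big|\mathbb E_xH-\mathbb E\nabla^2\varphi(\xi)\big|^2\le\sum_{j\ge1}\theta^{2j}w_j=O(\theta^2).$$

Let $\tilde H$ be the Hermite truncation of $H$ to degree $D$ in $x$. It is the Hessian of a polynomial. By Markov's inequality, whp $G'$ satisfies the following, with Gaussian norms in $x$:
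$$\mathbb E_xH\succeq\tfrac\mu2I,\qquad\|H\|_2+\|\nabla H\|_2\le\text{poly},\qquad\|H-\tilde H\|_2\text{ is negligible}.$$
Fix such a $G'$.

Each entry of $H$ has the form $\partial_ru$ with $|u|\le3$. Gaussian integration by parts gives
$$\mathbb E(\partial_ru)^4=\mathbb E\,u\,\big[x_r(\partial_ru)^3-3(\partial_ru)^2\partial_r^2u\big].$$
By Hölder's inequality, $\|H\|_4\le$ poly.

From now on $L^p$ norms refer to the uniform measure on $b$, and $H_b=H(x_b)$. Whp over $G$, both $|G|$ and $\|H_b\|_4$ are at most poly, and $\|H_b-\tilde H(x_b)\|_2$ is negligible. Because $H_b\succeq0$, every vector $u$ with $|u|\le$ poly then satisfies
$$\|H_bu\|_2\le\|H_bu\|_1^{1/3}\|H_bu\|_4^{2/3}\le\text{poly}\cdot(\mathbb E_bH_b[u])^{1/6}.\tag{1}$$

Define linear maps
$$M_jz=\big(\nabla^l\tilde H(x_b)\,z\big)_{0\le l\le j,\ b},$$
where the target carries the Euclidean norm that sums over $l$ and averages over $b$. Each $M_j$ is a polynomial of degree at most $D$ in $G$. The derivative $\partial/\partial G_{ri}$ acts on it as $(b_i/\sqrt k)\,\partial_r$.

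**Step 2: no vector is killed by all low-order derivatives.** Let $\mathcal N=x\cdot\nabla-\sum_r\partial_r^2$, which multiplies the degree-$j$ Hermite component $H^{(j)}$ by $j$. Let $q(t)=\prod_{i=1}^J(1-t/i)$. Then
$$\mathbb E_G\Big|\mathbb E_b\big(q(\mathcal N)\tilde H\big)(x_b)-\mathbb E_xH\Big|^2=\sum_{J<j\le D}q(j)^2\;\mathbb E\Big(\frac{\langle b,b'\rangle}{k}\Big)^{j}\;\mathbb E_x|H^{(j)}|^2 .$$
Here $|q(j)|\le j^J$. The moment $\mathbb E|\langle b,b'\rangle/k|^j$ is nonincreasing in $j$, and for $j\le\sqrt k$ it is at most $(j/k)^{j/2}\le k^{-j/4}$. So the sum is $O_J(k^{-J/4})\,\mathbb E_x|H|^2$.

Choose the constant $J$ so large that whp the difference on the left is at most $\mu/4$. The operator $q(\mathcal N)$ has order $2J$, and its coefficients at $x_b$ are at most poly. Hence, for some constant $C_1$,
$$|M_{2J}z|\ge n^{-C_1}\qquad\text{for all unit }z.\tag{2}$$

**Step 3: approximate null vectors are killed by derivatives.** Put $W=n^4dk(dD)^2$. Prescribe $O(1)$ numbers of the form $\eta=n^{-A}$, with $A>0$ constant. Whp the conclusion of Lemma 4 holds for all these $\eta$, all $M_j$ with $j<2J$, and all variables $G_{ri}$.

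We claim that there are constants $c,C>0$, independent of the exponents $A$, such that for each prescribed $\eta$ and each $j<2J$,
$$|z|\le1,\ \ |M_jz|\le\eta\quad\Longrightarrow\quad|M_{j+1}z|\le n^C\eta^c.\tag{3}$$
In this step "poly" is independent of $A$, and $\approx$ means equality up to $\text{poly}\cdot\eta$ in $L^2(b)$.

*The case $j=0$.* Let $S_b$ be the matrix whose $r$-th column is $\partial_r\tilde H(x_b)z$. It is symmetric because $\tilde H$ is a Hessian. Lemma 4, applied column by column, gives matrices $Z_1,\dots,Z_k$ of norm at most poly, independent of $b$, with
$$H_bZ_i\approx b_iS_b .$$
Write $Z=Z_1$. Then
$$H_bZ_i\approx Z_i^\top H_b,\qquad H_bZ_i\approx b_ib_1H_bZ.\tag{4}$$

For an index set $I$, let $Z_I=\prod_{i\in I}Z_i$ in increasing order, and let $b_I=\prod_{i\in I}b_i$. For $|I|=l$ bounded, we have $H_bZ_I\approx b_Ib_1^lH_bZ^l$. This follows from (4) by induction:
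$$H_bZ_iZ_I\approx Z_i^\top H_bZ_I\approx b_Ib_1^lZ_i^\top H_bZ^l\approx b_ib_Ib_1^{l+1}H_bZ^{l+1}.$$

Choose a constant power of two $m\ge2$ with $K=\binom km\ge n^2$. Fix a unit vector $y$ and put $u=Z^my$. The space
$$\mathcal W=\Big\{(\lambda_I)_{|I|=m}:\ \sum_I\lambda_IZ_Iy=0\Big\}\subset\mathbb R^K$$
has codimension at most $d$. Let $\chi(b)=(b_I)_{|I|=m}$. For each unit $\lambda\in\mathcal W$ we have $\langle\lambda,\chi(b)\rangle H_bu\approx0$. Summing squares over an orthonormal basis of $\mathcal W$ gives
$$|\mathrm{proj}_{\mathcal W}\chi(b)|\cdot H_bu\approx0 .$$

Now $|\chi(b)|^2=K$. In an orthonormal basis of $\mathcal W^\perp$, each of the at most $d$ coordinates of $\chi(b)$ is a degree-$m$ polynomial in $b$ with $L^2$ norm 1. By Bonami's hypercontractive inequality, its $L^p$ norm is at most $p^{m/2}$ for all $p\ge2$. Since $K/d\ge n$, it follows that $|\mathrm{proj}_{\mathcal W}\chi(b)|^2\ge K/2$ outside a set of $b$ of negligible measure. Using Cauchy–Schwarz on that set, we obtain $\|H_bu\|_1\le\text{poly}\cdot\eta$.

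Let $e_l=\mathbb E_bH_b[Z^ly]$. We have shown that $e_m\le\text{poly}\cdot\eta$. By (4) and positivity,
$$e_l\le\mathbb E_b\langle y,H_bZ^{2l}y\rangle+\text{poly}\cdot\eta\le\sqrt{e_0e_{2l}}+\text{poly}\cdot\eta .$$
Hence $e_1\le\text{poly}\cdot\eta^{1/m}$. By (1), $\|H_bZy\|_2\le\text{poly}\cdot\eta^c$ with $c=1/(6m)$. Since $y$ was arbitrary and $S_b\approx b_1H_bZ$, this proves (3) for $j=0$.

*The case $j\ge1$.* Fix $r$ and write $\partial=\partial/\partial G_{r1}$. Lemma 4 gives $z'$ with $|z'|\le2W$ and $|\partial M_jz-M_jz'|\le2W\eta$. Dropping the block of top order gives
$$|M_{j-1}z'|\le2W\eta+|\partial M_{j-1}z|\le3W\eta .$$
Apply (3) for $j-1$ to $z'/(3W)$. This yields $|M_jz'|\le\text{poly}\cdot\eta^c$, and so $|\partial M_jz|\le\text{poly}\cdot\eta^c$. Summing over $r$ proves (3). The constant $C$ is increased only $O(1)$ times.

**Step 4: conclusion.** Prescribe $\eta_{2J}=n^{-C_1-1}$ and $\eta_j=(n^{-C}\eta_{j+1})^{1/c}$. If a unit vector $z$ had $|M_0z|\le\eta_0$, then (3) would give $|M_{2J}z|\le\eta_{2J}$, contradicting (2).

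So $\|H_bz\|_2\ge\eta_0/2$ for every unit $z$. By (1), $\mathbb E_bH_b[z]\ge n^{-O(1)}$. ∎

## 4. A line search makes the curvature observable

The curvature found in Theorem 5 may be concentrated on thin kinks, which random points miss. A one-dimensional proximal step spreads it out.

Let $\varphi$ be any convex 2-Lipschitz function, and let $\bar\varphi=\mathbb E\varphi(\cdot+\xi)$. Gaussian integration by parts shows that $\nabla^2\bar\varphi$ is bounded by 2 and is 4-Lipschitz in operator norm. Suppose that
$$\nabla^2\bar\varphi(x_0)\succeq2\mu I.\tag{5}$$
Let $\sigma=\mu/n^2$, and fix a matrix $0\prec\Gamma\preceq\sigma^2I$. Draw $v\sim N(0,\sigma^2I)$ independently of $G,G'$. Define
$$F(y)=\min_{t\in\mathbb R}\big\{\varphi(y+tv)+t^2/2\big\},\qquad Y=x_0+X+s+rv,\tag{6}$$
where $s\sim N(0,\Gamma)$ and $r$ is uniform on $[-2,2]$. The function $F$ is convex and 2-Lipschitz.

We will use the fact that translating $Y$ by $u$ changes its law, given $G,G',v$, by at most $|\Gamma^{-1/2}u|$ in total variation.

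**Proposition 6.** *There is $\rho=n^{-O(1)}$, independent of $\varphi$ and $\Gamma$, such that whp over $G,G',v$,*
$$\Pr_{a,b,s,r}\big(\Delta_{hz}F(Y)\ge\rho h^2\big)\ge4\rho$$
*for all unit $z$ and all $0<h\le\rho/|\Gamma^{-1/2}z|$.*

*Proof.* First suppose that $\varphi$ is smooth as in Theorem 5. Whp $|v|\le\sigma n$. Let $t$ be uniform on $[-1,1]$, and put
$$p=x_0+X+s+tv,\qquad B=\nabla^2\varphi(p).$$
By (5), Theorem 5 applies, with room to spare, to $x\mapsto\mathbb E_{s,t}\varphi(x_0+x+s+tv)$. So whp $\mathbb E_{a,b,s,t}B\succeq\lambda I$ with $\lambda=n^{-O(1)}$.

Call an outcome *bad* if $B[v]<\beta\|B\|$. Regard $G,G',v$ as random again. Given $a,b,s,t$ and $p$, the vector $v$ is Gaussian with covariance at least $\sigma^2I/2$. Testing against a top eigenvector of $B$ shows that the conditional probability of a bad outcome is at most $2\sqrt\beta/\sigma$. Integration by parts in $X$ gives $\mathbb E\operatorname{tr}B\le2\sqrt d$. For a suitable $\beta=n^{-O(1)}$, Markov's inequality now gives, whp,
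$$\mathbb E_{a,b,s,t}\,B\,\mathbf 1_{\text{not bad}}\succeq\lambda I/2 .$$

Fix $a,b,s$. The minimum defining $F(Y)$ is attained at the point $p$ whose parameter $t$ solves $r=t+\partial_v\varphi(p)$. Hence $dr=(1+B[v])\,dt$, and $|t|\le1$ implies $|r|\le2$. Moreover,
$$\nabla^2F(Y)=B-\frac{Bvv^\top B}{1+B[v]}\succeq\frac{B}{1+B[v]} .$$
Let $\Psi=B/(1+B[v])$ when $|t|\le1$ and the outcome is not bad, and let $\Psi=0$ otherwise. Then $\|\Psi\|\le1/\beta$, and the change of variables gives $\mathbb E_{a,b,s,r}\Psi\succeq\lambda I/4$. So for some $\rho_0=n^{-O(1)}\le1$ and every unit $z$,
$$\Pr\big(\partial_z^2F(Y)\ge\rho_0\big)\ge\rho_0 .$$

Put $\rho=\rho_0^2/16$. We have
$$h^{-2}\Delta_{hz}F(Y)\ge\int_{-1}^1(1-|u|)\min\{\rho_0,\partial_z^2F(Y+uhz)\}\,du .$$
The right side lies in $[0,\rho_0]$, and by the translation bound its mean is at least $\rho_0^2/2$. So it is at least $\rho_0^2/4$ with probability at least $\rho_0/4$. This proves the smooth case.

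For general $\varphi$, apply this argument to a sequence of mollifications. By Fatou's lemma, whp the conclusion holds for infinitely many of them. Their functions $F$ converge uniformly, so the conclusion passes to the limit. ∎

## 5. Storing a metric in few vectors

Assume $\varepsilon\le1/2$. Define
$$g(x)=f(x)+3\varepsilon^{-3}\big(|x|^2-(1-\varepsilon)^2\big)_+^3\quad\text{on }\mathbb B,$$
and $g=+\infty$ elsewhere. Let $x^*$ minimize $g$, with value $g^*$. Then $f\le g$ and $g^*\le\min f+\varepsilon$.

We consider level sets $K_\ell=\{g\le\ell\}$ with $\ell\le1$ and gap $\gamma=\ell-g^*\ge\varepsilon/(6d)$. Such a set lies in the interior of $\mathbb B$. Since $K_1\supset\frac12\mathbb B$, convexity shows that $K_\ell$ contains a ball of radius $\gamma/4$.

Suppose that $c+E\subset K_\ell\subset c+\text{poly}\cdot E$ for an ellipsoid $E$ centered at 0. Then $c$ is a convex combination of $x^*$, with weight $1/\text{poly}$, and a point of $K_\ell$. Hence
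$$g(c)\le\ell-2^{-O(L)}.\tag{7}$$
So the gauge (Minkowski functional) of $K_\ell-c$ can be computed accurately by bisection along rays.

**Proposition 7.** *Suppose we are given $\ell$, $c$, and a subroutine that accurately computes the entries of a matrix $A$ with*
$$c+\tfrac12A\mathbb B\subset K_\ell\subset c+4d\,A\mathbb B.\tag{8}$$
*With poly time, poly calls and $O(n^{1+\delta})$ bits, we can write a record that defines a symmetric matrix $P$ with $O(L)$-bit entries, such that whp*
$$n^{-O(1)}I\preceq A^\top PA\preceq n^{O(1)}I .$$
*Each entry of $P$ is computed deterministically from the record and the oracle, without using $A$. This takes $O(n^{1+\delta})$ bits and time $n^{O(\log L)}$, or time poly if $f$ is $L$-tame.*

*Proof.* Let $p$ be the gauge of $K_\ell-c$, and put $\varphi=(1+p^4)^{1/4}$, which is convex.

We analyze the construction in the *normalized coordinates* $u$ given by $x=Au$, in which $P$ becomes $A^\top PA$. In these coordinates $\varphi$ is 2-Lipschitz, $\varphi(0)=1$ and $\varphi(u)\ge|u|/(4d)$. The singular values of $A$ lie in $[2^{-O(L)},2]$, so "accurately" has the same meaning in both coordinate systems.

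**Finding $x_0$.** Draw $w$ uniformly from the centered cube of half-width $1/(8d^{3/2})$. The function $\psi=\bar\varphi-\langle w,\cdot\rangle$ satisfies $\psi(u)\ge|u|/(8d)$ and $\psi(0)\le3\sqrt d$. Its Hessian is positive definite, since $\bar\varphi$ is the Gaussian smoothing of a coercive convex function.

Its minimizer $u(w)$ therefore has norm $O(d^{3/2})$ and Jacobian $\nabla^2\bar\varphi(u(w))^{-1}$. Integrating each $\partial u_i/\partial w_i$ over the cube shows that this Jacobian has expected trace $O(d^4)$. So whp $\nabla^2\bar\varphi(u(w))\succeq4\mu I$.

Then (5) holds throughout the ball of radius $\mu/2$ about $u(w)$, and $|\nabla\psi|\ge\mu^2$ outside that ball. Gradient descent finds a point $x_0$ with $|\nabla\psi(x_0)|<\mu^2$ in poly steps, whp. The gradients are estimated to accuracy $1/\text{poly}$ by running averages, using
$$\nabla\bar\varphi(u)=\mathbb E\,(\varphi(u+\xi)-\varphi(u))\,\xi .$$

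**Blocks.** The record consists of $\ell$, $c$, $Ax_0$ and one or more independent *blocks*. A block contains accurate values of $AG$, $AG'$ and $Av$. It also contains a seed for $N=$ poly pairwise independent samples $Y_1,\dots,Y_N$ from (6).

The seed is standard. One sample is a function of $O(d+k)$ uniform random numbers. Store $\lceil\log_2(N+1)\rceil$ random strings, and take the leading $O(L)$ digits of these numbers from the XOR of the strings selected by the binary digits of $i$. In the analysis, the remaining digits are independent. Whp the leading digits determine all samples accurately.

Given a block and the entries of a factor of $\Gamma$, we can compute $Y_i$ accurately in the original coordinates. We can also evaluate $F$ accurately, by ternary search over $t\in[-1,1]$. Neither computation uses $A$.

**General $f$.** We construct matrices $P_j$ and known numbers $\kappa_j$ with
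$$\kappa_j^{-1}I\preceq P_j\preceq I\quad\text{in normalized coordinates.}$$
Start with $P_0=I/4$ in the original coordinates and $\kappa_0=2^{O(L)}$.

At step $j$, use a fresh block with $\Gamma=\sigma^2(\kappa_jP_j)^{-1}$. Lemma 2 supplies a factor of $\Gamma$. Let $P_{j+1}$ be an accurate approximation of
$$\frac12P_j+\frac1{16N}\sum_{i=1}^N\nabla F(Y_i)\nabla F(Y_i)^\top.\tag{9}$$

The gradients are obtained by forward differences in the original coordinates, as in [9]. For a convex $\Lambda$-Lipschitz function on a line, the error of a forward difference with step $h$ has integral at most $2\Lambda h$. Given $v$ and $P_j$, each $Y_i$ is a Gaussian of covariance $AA^\top$ plus an independent vector. So the expected error is $2^{O(L)}h$. With a suitable $h=2^{-O(L)}$, all gradients are accurate whp.

The matrix (9) is at most $\frac34I$. For the lower bound, fix a unit vector $z$ and take $h=\rho/|\Gamma^{-1/2}z|$. By convexity,
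$$\Delta_{hz}F(Y)\le h\big(\partial_zF(Y+hz)-\partial_zF(Y-hz)\big).$$
By Proposition 6, for one of the two signs we have $|\partial_zF(Y\pm hz)|\ge\rho h/2$ with probability at least $2\rho$. The translation bound then gives
$$\Pr\Big((\partial_zF(Y))^2\ge\frac{\rho^4\sigma^2}{4\kappa_jP_j[z]}\Big)\ge\rho .$$
By Lemma 3, whp the quadratic form (9) is at least
$$\frac{P_j[z]}2+\frac{n^{-O(1)}}{\kappa_jP_j[z]}\ \ge\ \frac{n^{-O(1)}}{\sqrt{\kappa_j}}$$
at every unit $z$.

So we may take $\kappa_{j+1}=n^C\sqrt{\kappa_j}$, with $C$ independent of $j$. This gives $\kappa_j\le n^{2C}\kappa_0^{2^{-j}}$. In particular $\kappa_j=2^{O(L)}$ uniformly in $j$, so one precision serves for all steps. After $\lceil\log_2L\rceil$ steps, $\kappa_j\le$ poly, and we take $P=P_j$.

An entry of $P_{j+1}$ costs poly time and poly entries of $P_j$. The total time is therefore $n^{O(\log L)}$. The $O(\log L)$ blocks and the recursion stack occupy $O(kn\log^2n)=O(n^{1+\delta})$ bits.

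**Tame $f$.** Here one block suffices, with $\Gamma=\sigma^2(\kappa_0P_0)^{-1}$. We first show that second differences of $F$ converge quickly.

Let $u$ be the restriction of $F$ to any unit-speed line in the original coordinates. We claim that, for $h\le2^{-CL}$ with $C$ a large constant,
$$\big|h^{-2}\Delta_hu(t)-u''(t)\big|\le h^{1/4}\quad\text{outside a set of measure }2^{O(L)}h^{1/4}.\tag{10}$$

In case (S), (7) gives $\langle\nabla g(x),x-c\rangle\ge2^{-O(L)}$ on $\partial K_\ell$. By implicit differentiation and homogeneity, the derivatives of $p^4$ of order $j\le3$ are bounded almost everywhere by $2^{O(L)}|x|^{4-j}$. So the Hessian of $\varphi$ is bounded and Lipschitz, with constants $2^{O(L)}$. The formula for $\nabla^2F$ in Section 4 shows the same for $F$, and (10) follows.

In case (A), $u$ depends only on a section of $K_\ell$ through $c$ of dimension at most three. This section is spanned by $v$ and two points of the line. So $u$ is defined by a first-order formula with a bounded number of variables, involving $2^{O(L)}$ polynomials of degree $2^{O(L)}$.

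With a bounded number of variables, quantifier elimination increases the number and degrees of the polynomials only polynomially [10]. The line therefore splits into $2^{O(L)}$ intervals on whose interiors $u''$ is continuous and monotone.

We have $u''\ge0$ and $\int u''\le2^{O(L)}$. By monotonicity, $u''\le2^{O(L)}h^{-1/2}$ at distance at least $\sqrt h$ from the endpoints. Delete the points within $2\sqrt h$ of an endpoint. On the remaining set, the error in (10) is at most $|u''(t+h)-u''(t-h)|$, whose integral is at most $2^{O(L)}\sqrt h$. Markov's inequality gives (10).

Now let $B(y)\succeq0$ be the Hessian of $F$, which exists almost everywhere by Alexandrov's theorem. Along any fixed direction, the conditional density of $s$ is at most $2^{O(L)}$. So (10), with a small $h=2^{-O(L)}$, has two consequences.

- Whp all entries of all $B(Y_i)$ can be computed accurately from second differences along the original coordinate directions $e_l$ and $e_l+e_{l'}$.
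- On the event of Proposition 6, $\Pr(B(Y)[z]\ge\rho/2)\ge\rho$ for every unit $z$ in normalized coordinates.

Let $P$ be an accurate approximation of $\frac1N\sum_iB(Y_i)$. Lemma 3 gives the lower bound on $P$.

For the upper bound, note that $B$ is dominated by the distributional Hessian of $F$. Integration by parts in $X$ then gives $\mathbb E\operatorname{tr}B(Y_i)\le2\sqrt d$ in normalized coordinates. Markov's inequality completes the proof. ∎

## 6. Proof of Theorem 1

The outer loop shrinks a level set by random sampling, in the spirit of [11]. We use two published facts.

**Grid walk** [12, 13]. Divide a cube in $\mathbb R^d$ into $m^d$ equal cells. Let $V$ be convex, with oscillation at most 1 on each cell. The lazy nearest-neighbor Metropolis walk on the cell centers, with weights $e^{-V}$, is within $\eta$ of stationarity in total variation after $(dm\log(2/\eta))^{O(1)}$ steps from any start.

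**Inertia ellipsoid** [14]. A convex body with centroid $\bar c$ and covariance $\Sigma$ contains $\bar c+\Sigma^{1/2}\mathbb B$ and is contained in $\bar c+(d+1)\Sigma^{1/2}\mathbb B$.

At the start of a phase we hold a level $\ell$ with gap $\gamma\ge\varepsilon/(6d)$, a point $c$, and a record for a matrix $P$. They satisfy
$$c+Q^{-1}E\subset K_\ell\subset c+QE,\qquad E=\{x:P[x]\le1\}.\tag{11}$$
Here $Q$ is a fixed power of $n$, chosen below. Initially $(\ell,c,P)=(1,0,I)$. A phase has four steps.

**1. Sample.** Write $P=R^\top R$ and use the coordinates $R(x-c)$, which Lemma 2 makes available. In them the gauge $p$ of $K_\ell-c$ is $Q$-Lipschitz, and the body lies in $[-Q,Q]^d$.

On that cube, the density proportional to $\exp(-\Lambda(p-1)_+)$ is within $O(d/\Lambda)$ of the uniform law on the body. Run the grid walk with $\Lambda$ and $m$ equal to large powers of $n$, and then pick a uniform point of the final cell. For any prescribed $\eta=1/\text{poly}$, this accurately samples a fixed law $\nu$ that is within $\eta$ of uniform on $K_\ell$. It uses $O(n)$ extra bits and poly entries of $P$.

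**2. Lower the level.** The body $x^*+(1-\frac1{2d})(K_\ell-x^*)$ has at least half the volume of $K_\ell$. On it, $g\le\ell-\gamma/(2d)$. Keeping the best of $n$ samples, whp we obtain a point $y$ and a number $\hat g$ with
$$g(y)\le\hat g\le\ell-\gamma/(3d).$$

If $\ell-\hat g\le\varepsilon/(3d)$, then $\gamma\le\varepsilon$. We output $y$, which satisfies $f(y)\le\min f+2\varepsilon$.

Otherwise let $\ell'$ be $(\ell+\hat g)/2$, rounded up accurately. The new gap lies between $\varepsilon/(6d)$ and $(1-\frac1{7d})\gamma$. By convexity,
$$\tfrac12(K_\ell+y)\subset K_{\ell'}\subset K_\ell.\tag{12}$$

**3. Restore the quality of the rounding.** This step prevents polynomial losses from compounding across phases. Work in the coordinates of Step 1. By (11) and the inertia-ellipsoid bound, the covariance of $K_\ell$ has eigenvalues between $1/\text{poly}$ and poly.

Estimate the centroid by a running average, and store it as $c'$. The covariance is too large to store, so we make its estimates reproducible by the random rounding of Saks and Zhou [15].

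Store one random shift in $[0,\eta]$. Whenever an entry of the covariance of $\nu$ is requested, estimate it afresh to within $\eta n^{-6}$, with failure probability $2^{-n}$. By Hoeffding's inequality, poly samples suffice. Then add the shift and round down to a multiple of $\eta$.

Whp no shifted true entry is within $\eta n^{-6}$ of a rounding boundary. So whp all requests return entries of one fixed symmetric matrix $\tilde\Sigma$, which is within $\text{poly}\cdot\eta$ of the covariance of $K_\ell$.

Let $\tilde\Sigma=\tilde R^\top\tilde R$ and $A=R^{-1}\tilde R^\top$. If $\eta$ is a small enough inverse power of $n$, the inertia-ellipsoid bound gives (8) with center $c'$. Lemma 2 computes the entries of $A$.

**4. Write a new record.** Apply Proposition 7 to $(\ell,c',A)$ to obtain a record for a matrix $P'$. Put $c''=(c'+y)/2$. By (8) and (12),
$$c''+\tfrac14A\mathbb B\subset K_{\ell'}\subset c''+8d\,A\mathbb B .$$
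The constants in Proposition 7 do not depend on $Q$. So $(\ell',c'',P')$ satisfies (11), provided $Q$ was chosen as a large enough power of $n$. The new record makes no reference to the old one, which we now erase.

**Resources.** There are $O(d\log(d/\varepsilon))=O(n)$ phases, and each fails with probability $O(n^{-4}\log n)$. A phase uses poly time and poly entries of the current matrix $P$. By Proposition 7, each entry costs $n^{O(\log L)}$, or poly when $f$ is tame.

At most two records are held at any time, so the memory is $O(n^{1+\delta})$ bits. Replacing $\varepsilon$ by $\varepsilon/2$ proves Theorem 1. ∎

## 7. What is not proved

The exponents grow very quickly as $\delta\to0$, so these algorithms are not practical.

Question 2 of [2] asks for polynomially many queries with $\tilde O(d)$ memory when $\log(1/\varepsilon)=d^{o(1)}$. Theorem 1 uses randomization and $d^{1+\delta}$ memory, and its bound is polynomial only for tame functions. For arbitrary convex functions it gives $d^{O(\log\log(d/\varepsilon))}$. Whether that $\log\log$ can be removed remains open.
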